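# Uniform boundedness and Lang's height conjecture for Hénon maps and rational maps over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over function fields of curves in characteristic zero, we prove the uniform boundedness conjecture and the dynamical Lang conjecture for all non-isotrivial Hénon maps, including compositions with arbitrary Jacobian, and for all non-isotrivial rational maps of $\mathbb P^1$. The number of rational preperiodic points is bounded in terms of the degree of the map and the gonality of the field alone. The proof shows that points of small canonical height satisfy a common differential equation of bounded degree.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic zero, and let $K=k(t)$. For a finite extension $L/K$ and a place $v$ of $L/k$, put $|a|_v=\exp(-\operatorname{ord}_v a)$. The projective and affine heights of a vector $a$ over $L$ are
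$$h[a]=\frac1{[L:K]}\sum_v\log\max_i|a_i|_v,\qquad h(a)=h[1:a].$$
A map over $\bar K$ is *isotrivial* if it is conjugate over $\bar K$ to a map defined over $k$.

A *Hénon map in normal form* is a composition
$$f=g_r\circ\dots\circ g_1,\qquad g_i(x,y)=(y,\ p_i(y)-\delta_ix).$$
Here $\delta_i\ne0$, and $p_i$ is monic of degree $d_i\ge2$ and *centered*, meaning that it has no term of degree $d_i-1$. The degree of $f$ is $d=d_1\cdots d_r$. Every polynomial automorphism of the plane of dynamical degree $d\ge2$ is conjugate over $\bar K$ to such a map [FM].

Let $h(f)$ be the affine height of the vector formed by the $\delta_i$ and the coefficients of the $p_i$. The canonical height [Ka, I1] is
$$\hat h_f=\hat h_f^++\hat h_f^-,\qquad \hat h^\pm_f(P)=\lim_{n\to\infty} d^{-n}h(f^{\pm n}P).$$

**Theorem A.** *For $d\ge2$ and $e\ge1$ there are $\varepsilon>0$ and $B$, depending only on $d$ and $e$, with the following property. If $f$ is a Hénon map in normal form of degree $d$ over $\bar K$ and $h(f)>0$, then*
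$$\#\{P\in\mathbb A^2(\bar K):\ [K(f,P):K]\le e,\ \ \hat h_f(P)\le\varepsilon\, h(f)\}\le B .$$

For rational maps, fix a closed embedding over $\mathbb Q$ of the moduli space $M_d=\mathrm{Rat}_d/\mathrm{PGL}_2$ in an affine space. Let $h_M(f)$ be the height of the class of $f$. It is positive exactly when $f$ is not isotrivial. Put $\hat h_f(x)=\lim d^{-n}h(f^nx)$.

**Theorem B.** *For $d\ge2$ and $e\ge1$ there are $\varepsilon>0$ and $B$, depending only on $d$ and $e$, with the following property. If $f\in\mathrm{Rat}_d(\bar K)$ is neither isotrivial nor a Lattès map, then*
$$\#\{x\in\mathbb P^1(\bar K):\ [K(f,x):K]\le e,\ \ \hat h_f(x)\le\varepsilon\, h_M(f)\}\le B .$$

Classical results on elliptic curves cover Lattès maps, so they need not be excluded from the following corollaries.

**Corollary C (uniform boundedness).** *There is a constant $B(d,e)$ such that, for the function field $L$ of any curve over $k$ of gonality at most $e$:*

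1. *a non-isotrivial rational map of degree $d\ge2$ over $L$ has at most $B(d,e)$ preperiodic points in $\mathbb P^1(L)$;*
2. *a non-isotrivial polynomial automorphism of $\mathbb A^2_L$ of dynamical degree $d\ge2$ has at most $B(d,e)$ periodic points in $\mathbb A^2(L)$.*

**Corollary D (dynamical Lang conjecture).** *Let $L/K$ be finite and $d\ge2$. There is $c>0$ such that:*

1. *$\hat h_f(P)\ge c\,h(f)$ for every Hénon map $f$ in normal form of degree $d$ over $L$ and every non-periodic $P\in\mathbb A^2(L)$;*
2. *$\hat h_f(x)\ge c\,h_M(f)$ for every $f\in\mathrm{Rat}_d(L)$ and every non-preperiodic $x\in\mathbb P^1(L)$.*

*If Lattès maps are omitted, $c$ depends only on $d$ and $[L:K]$.*

**Corollary E.** *There is $N_0(d,e)$ with the following property. Let $(f_b)$ be a non-isotrivial family of maps as in Corollary C, parametrized by a curve over a number field $E$. For each $N>N_0$, there are only finitely many pairs $(b,P)$ of degree at most $e$ over $E$ such that $P$ has exact period $N$ under $f_b$.*

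### Previous results

*Hénon maps.* Ingram [I1, Theorems 1.2 and 1.4] bounded the number of periodic points of $(y,x+p(y))$ over function fields, and proved a Lang-type inequality for $(y,x+y^2+b)$. His constants depend on the number of places of bad reduction. He asked for a treatment of other Jacobians, and suggested that the constants in the latter theorem should be absolute; see also his section of [H]. Mello [Me] extended the inequality to $(y,x+y^D+b)$. Gauthier and Vigny [GV] proved that, for any non-isotrivial Hénon map, points of canonical height zero are periodic. Theorem A removes the dependence on bad reduction, for all Hénon maps.

*Rational maps.* Corollary C(1) is the function field form of the Morton–Silverman conjecture [MS] on $\mathbb P^1$. It gives the one-dimensional case of the Geometric Uniform Boundedness Conjecture of [JX]. Corollary D(2) is the function field form of Silverman's conjecture [Si, Conjecture 4.98]; see the remark in §7. The best earlier results are these.

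- Benedetto [Be] and Yap [Ya] gave bounds depending on the number of bad places.
- Doyle and Poonen [DP] proved uniform boundedness for $z^d+c$.
- Ji and Xie [JX] proved it for maps lying over any fixed curve in $M_d$, with a constant depending on that curve.
- Looper [Lo] proved both conjectures for polynomials, assuming the $abcd$ conjecture.

The analogues for abelian varieties over function fields were recently proved by Looper and Yap [LY]; see also [GG]. Over number fields, R. Zhang [RZ] has proved uniform boundedness for $z^d+c$ with $d\ge4$. Our method needs a derivation, and it does not prove the number field conjectures.

### The method

Write $\dot a=da/dt$. Differentiate $z=f^n(x)$ and eliminate $x$. This gives a relation $R(z,\dot x,\dot z)=0$ of degree $O(d^n)$. One coefficient of $R$ is essentially the discriminant of $f^n-z$, whose height is at least a constant times $n\,d^n\,h_M(f)$.

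The extra factor $n$ is the key point. It makes the hypersurface $R=0$ so high, relative to its degree, that its points of height $O(h_M(f))$ lie on a second hypersurface. Hence all small points satisfy one differential equation of bounded degree. Since $f$ preserves no differential equation, there are boundedly many such points.

Differentiating rational points goes back to Manin, and jet spaces are used in this way by Buium [Bu]. Lemma 2.2 is an elementary version, for hypersurfaces, of S. Zhang's inequality on the essential minimum [SZ]. For rational maps, the discriminant bound comes from Ingram's theorem on the critical height [I2]. For Hénon maps, which have no critical points, we prove it in §4.

## 2. Three general lemmas

The derivation $d/dt$ extends uniquely to $\bar K$. It preserves every finite extension of $K$, and its field of constants is $k$. A dot over a polynomial or a map denotes differentiation with respect to $t$ with the variables held fixed. A prime denotes differentiation in the variable.

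For a nonzero polynomial $R$, let $\|R\|_v$ be the largest absolute value of a coefficient, and let $h[R]$ be the projective height of its coefficients. Then $h[R]\ge0$, and $h[RS]=h[R]+h[S]$ by Gauss's lemma. Zeros and critical points are counted with multiplicity unless we say otherwise.

**Lemma 2.1.** *If $[K(a):K]\le e$, then $h(\dot a)\le 2e\,h(a)$.*

*Proof.* We may assume $a\notin k$. Let $T\in k[t,X]$ be irreducible with $T(t,a)=0$. Its degree in $X$ is $e'=[K(a):K]$, and its degree in $t$ is $[K(a):k(a)]=e'h(a)$. We have $\dot a=-T_t(t,a)/T_X(t,a)$. At each place, numerator and denominator are bounded by $\max(1,|t|_v)^{e'h(a)}\max(1,|a|_v)^{e'}$. Take logarithms, sum over $v$, and use $h(t)=1$. ∎

**Lemma 2.2.** *Let $R\in\bar K[X_1,\dots,X_s]$ be a nonzero constant times a positive power of an irreducible polynomial $R_0$. Let $H\ge0$, and suppose that $h[R]/\deg R>2^{s+1}H$. Then there is a polynomial $G$ of degree at most $2\deg R$, not divisible by $R_0$, which vanishes at every $a\in\bar K^s$ with $R(a)=0$ and $h(a)\le H$.*

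*Proof.* By Gauss's lemma we may assume $R=R_0$. Put $\Delta=\deg R$. Let $V_j$ be the space of polynomials of degree at most $j\Delta$, and let $N_j=\dim V_j$. Then $N_2\le2^sN_1$. Let $I=RV_1\subset V_2$, and let $h[I]$ be the height of its Plücker vector in the monomial basis.

At a given place, scale $R$ to have norm $1$. Multiplication by its reduction is injective, so the wedge product of the $RX^\alpha$, $|\alpha|\le\Delta$, has norm $1$. Without the scaling, this wedge product has norm $\|R\|_v^{N_1}$. Thus $h[I]=N_1h[R]$.

Suppose that $G$ does not exist. Then $I$ is the common kernel of the evaluations at $N_2-N_1$ of the given points. Each evaluation vector has height at most $2\Delta H$. A subspace and its annihilator have the same Plücker coordinates, up to order and sign. Hence
$$N_1h[R]=h[I]\le(N_2-N_1)\,2\Delta H\le 2^{s+1}N_1\Delta H,$$
contrary to the hypothesis. ∎

Now let $X=\mathbb P^1$ and $S=\mathrm{Rat}_d$, or let $X=\mathbb A^2$ and let $S$ be the variety of normal forms of degree $d$. The latter is a finite disjoint union indexed by $(d_1,\dots,d_r)$. These varieties are defined over $\mathbb Q$.

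A $\bar K$-point $P$ of such a variety has a *jet* $jP=(P,\dot P)$ in its tangent bundle. The evaluation map $S\times X\to X$ has a differential $TS\times TX\to TX$. For $f\in S(\bar K)$, substituting $jf$ gives a morphism $F:TX\to TX$ over $\bar K$. In affine coordinates,
$$F(x,u)=\bigl(f(x),\ Df(x)u+\dot f(x)\bigr).$$
The chain rule gives $F(jP)=j(fP)$.

Call $f$ *differentially free* if every proper closed subset $Z\subset TX_{\bar K}$ with $F(Z)\subset Z$ has finite image in $X$. For a nonzero polynomial $\Psi(x,u)$, let $Z(\Psi)\subset TX$ be its zero set, together with the fibre over $\infty$ when $X=\mathbb P^1$.

**Lemma 2.3.** *Given $d$ and $\Delta$, there are $M$ and $B$ with the following property. If $f\in S(\bar K)$ is differentially free and $\Psi\neq0$ has degree at most $\Delta$, then at most $B$ points $P\in X(\bar K)$ satisfy $j(f^iP)\in Z(\Psi)$ for all $0\le i\le M$.*

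*Proof.* Let $\Pi$ be the projective space of polynomials of degree at most $\Delta$. Write $F_\sigma$ for the self-map of $TX$ given by $\sigma\in TS$. The sets
$$\mathcal Y_n=\{(\sigma,\Psi,\xi)\in TS\times\Pi\times TX:\ F_\sigma^i(\xi)\in Z(\Psi)\text{ for }0\le i\le n\}$$
form a descending chain of closed subsets of a scheme of finite type over $\mathbb Q$. Choose $M$ with $\mathcal Y_M=\mathcal Y_{M+1}$. Choose $B$ bounding the number of irreducible components of the geometric fibres of $\mathcal Y_M\to TS\times\Pi$.

The fibre $Z$ over $(jf,\Psi)$ is a proper closed subset with $F(Z)\subset Z$, and it contains the jets of the points in question. Its image in $X$ is finite, and therefore has at most $B$ elements. ∎

## 3. Rational maps

For $f\in\mathrm{Rat}_d(\bar K)\subset\mathbb P^{2d+1}(\bar K)$, let $h(f)$ be its projective height. The usual resultant estimate gives $-(2d-1)h(f)\le h(fx)-d\,h(x)\le h(f)$. Hence
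$$|\hat h_f-h|\le3h(f).\tag{3.1}$$
Let $h_{\rm crit}(f)$ be the sum of $\hat h_f$ over the critical points of $f$. The chain rule gives $h_{\rm crit}(f^n)=n\,h_{\rm crit}(f)$.

**Lemma 3.1.** *There are $C,c>0$, depending only on $d$, such that for every $f\in\mathrm{Rat}_d(\bar K)$:*

1. *some $\gamma\in\mathrm{PGL}_2(\bar K)$ satisfies $[K(f,\gamma):K(f)]\le C$ and $h(\gamma f\gamma^{-1})\le C\,h_M(f)$;*
2. *if $f$ is not Lattès, then $h_{\rm crit}(f)\ge c\,h_M(f)$.*

*Proof.* (1) Given an irreducible closed $V\subset M_d$, choose a closed point in the fibre of $\mathrm{Rat}_d\to M_d$ over its generic point. This spreads out to a subvariety of $\mathrm{Rat}_d$ that lies in a standard affine chart and is finite and surjective over a dense principal open subset of $V$. By Noetherian induction, finitely many such open pieces cover $M_d$.

So $f$ has a conjugate $g$ whose affine coordinates are roots of monic polynomials taken from a fixed finite list. The coefficients of these polynomials are fixed rational functions over $\mathbb Q$, evaluated at the class of $f$. This bounds $[K(f,g):K(f)]$. It also gives $h(g)\le Ch_M(f)$, with no additive term because constants have height zero. The conjugacies from $f$ to $g$ form a Galois-stable set of cardinality $\#\mathrm{Aut}(f)$, which is bounded in terms of $d$. This bounds the degree of $\gamma$.

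(2) For arithmetic heights, Ingram [I2, Theorem 1] proved that $h_{\rm crit}\ge c\,h_M-c'$ on non-Lattès maps over $\bar{\mathbb Q}$, with $c>0$ and $c'$ depending only on $d$. We transfer this to $\bar K$.

Assume $h_M(f)>0$, and view $f$ and its critical points as a family over a curve $\Gamma$. The Lattès locus in $M_d$ consists of finitely many points and curves defined over $\bar{\mathbb Q}$ [Mi]. So only finitely many members $f_b$ of the family are Lattès.

Suppose first that $k=\bar{\mathbb Q}$. Apply Ingram's inequality to $f_b$, divide by the arithmetic height of $t(b)$, and let this height tend to infinity. By [CS, Theorem 4.1], the quotients of the specialized canonical heights tend to the canonical heights over $\bar K$. The same holds for $h_M$. Thus $h_{\rm crit}(f)\ge c\,h_M(f)$.

For general $k$, fix $n$. The data $\Gamma$, $t$, $f$ and the critical points $\zeta$ are defined over a finitely generated $\bar{\mathbb Q}$-subalgebra of $k$. A general specialization of this algebra to $\bar{\mathbb Q}$ gives a non-Lattès map $f_0$. It preserves $h(f)$, $h_M(f)$ and the numbers $h(f^n\zeta)$, because these are normalized degrees of maps from $\Gamma$. By (3.1),
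$$|h_{\rm crit}(f)-h_{\rm crit}(f_0)|\le 6(2d-2)d^{-n}h(f).$$
Apply the first case to $f_0$ and let $n\to\infty$. ∎

**Lemma 3.2.** *A non-isotrivial rational map is differentially free.*

*Proof.* Suppose that $Z$ is proper and closed, $F(Z)\subset Z$, and $Z$ has infinite image in $\mathbb P^1$. For all but finitely many $x$, the fibre $Z_x$ is finite, of a constant positive cardinality. Its barycentre $\xi(x)\in T_x\mathbb P^1$ defines a rational vector field $\xi$.

For general $x$, the map $F:T_x\to T_{f(x)}$ is an affine bijection. It sends $Z_x$ into, hence onto, $Z_{f(x)}$. Therefore
$$\xi\circ f=Df\cdot\xi+\dot f$$
as rational sections of $f^*T\mathbb P^1$. The section $\dot f$ is regular. So the polar divisor $D$ of $\xi$ satisfies $f^*D\le D$, which forces $D=0$.

Thus $\xi$ lies in the Lie algebra of $\mathrm{PGL}_2$, and $\dot f=\xi\circ f-Df\cdot\xi$ is tangent to the conjugacy class of $f$. Every coordinate $\sigma$ on $M_d$ then satisfies $\frac{d}{dt}\sigma(f)=D\sigma(\dot f)=0$. Hence $f$ is isotrivial. ∎

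**Proof of Theorem B.** Put $H=h_M(f)>0$. After conjugating as in Lemma 3.1 and enlarging $e$, we may assume that $h(f)\le CH$ and $h_{\rm crit}(f)\ge cH$.

Let $m=d^n$, with $n$ to be chosen, and write $f^n=U/V$ in lowest terms. Put
$$u_n(x,u)=(f^n)'(x)\,u+\frac{\dot UV-U\dot V}{V^2}(x).$$
This is the second coordinate of $F^n$. Define
$$R(z,u,w)=\operatorname{Res}_x\bigl(U-zV,\ \ wV-(U'-zV')u-(\dot U-z\dot V)\bigr),$$
where both arguments are regarded as having degree $m$ in $x$. Then $\deg R\le3m$.

At a root $\zeta$ of $U-zV$, the second argument equals $V(\zeta)(w-u_n(\zeta,u))$. Hence
$$R=\operatorname{Res}(U,V)\prod_\zeta\bigl(w-u_n(\zeta,u)\bigr).$$
Up to a nonzero constant, this is the characteristic polynomial of $u_n$ for the extension $\bar K(x,u)/\bar K(z,u)$, where $z=f^n(x)$. So $R$ is a constant times a power of the minimal polynomial $R_0$. By Gauss's lemma, $R_0$ lies in $\bar K[z,u,w]$ and generates the ideal of relations among $f^n(x),u,u_n$.

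The coefficient of $u^m$ in $R$ is $\pm\ell(z)^2\operatorname{Disc}_x(U-zV)$, where $\ell(z)\neq0$ is the coefficient of $x^m$ in $U-zV$. The order of this discriminant at $z_0\in\bar K$ is the number of critical points of $f^n$ above $z_0$. Using Gauss's lemma, $h(\infty)=0$ and (3.1), we get
$$h[R]\ \ge\sum_{\zeta\in\mathrm{Crit}(f^n)}h(f^n\zeta)\ \ge\ m\,n\,h_{\rm crit}(f)-6m\,h(f).$$
Therefore $h[R]/\deg R\ge(nc-6C)H/3$ whenever $nc\ge 6C$.

Call $x$ *small* if $[K(f,x):K]\le e$ and $\hat h_f(x)\le d^{-n}H$. For such $x$, both $x$ and $z=f^n(x)$ have height at most $(1+3C)H$. If both are finite, then $(z,\dot x,\dot z)$ is a zero of $R$. By Lemma 2.1 its height is at most $C_1H$, where $C_1=(1+4e)(1+3C)$.

Fix $n=n(d,e)$ with $(nc-6C)/3>16C_1$. Let $G$ be given by Lemma 2.2, with $s=3$ and height bound $C_1H$. Then
$$\Psi(x,u)=V(x)^{12m+1}\,G\bigl(f^n(x),u,u_n(x,u)\bigr)$$
is a nonzero polynomial whose degree is bounded in terms of $d$ and $e$. It vanishes where $V$ does. Thus $jx\in Z(\Psi)$ for every small $x$.

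Take $M$ and $B$ from Lemma 2.3, which applies by Lemma 3.2, and put $\varepsilon=d^{-n-M}$. If $x$ is counted in Theorem B, then $x,fx,\dots,f^Mx$ are all small. So there are at most $B$ such points. ∎

## 4. Hénon maps: a local estimate

Let $f$ be in normal form. Extend $p_i,\delta_i,d_i$ to all $i\in\mathbb Z$ with period $r$. Define polynomials $x_i\in\bar K[x,y]$ by $x_0=x$, $x_1=y$ and
$$x_{i+1}=p_i(x_i)-\delta_ix_{i-1}.\tag{4.1}$$
Then $x_i\circ f=x_{i+r}$ and $f^N=(x_{Nr},x_{Nr+1})$. Define $m_i$ for $i\in\mathbb Z$ by $m_1=1$ and $m_{i+1}=d_im_i$. For $n\ge1$, the polynomial $x_n$ has total degree $m_n$, and it is monic of degree $m_n$ in $x_1$.

Fix a place $v$ of $L=K(f)$. Embed $(L,|\cdot|_v)$ in a complete algebraically closed field $\Omega$ with value group $\mathbb R_{>0}$ and uncountable residue field. A bar over an integral element or polynomial denotes its reduction. Write $p_i=y^{d_i}+\sum_{l\le d_i-2}c_{il}y^l$, and put $\ell_v=\log^+\max_{i,l}(|c_{il}|,|\delta_i|)$.

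There is a unique $r$-periodic sequence of positive real numbers $\rho_i$ such that
$$\rho_i=\max\Bigl(\max_l|c_{il}|^{1/(d_i-l)},\ \ \rho_{i+1}^{1/d_i},\ \ (|\delta_i|\rho_{i-1})^{1/d_i}\Bigr).$$
Indeed, in logarithmic coordinates the right side is a $\frac12$-contraction for the sup norm. Going once around the period gives $\rho_i\ge\rho_i^{1/d}$, so $\rho_i\ge1$.

Put $\lambda_v=\max_i\log\rho_i$. The defining equation gives $\ell_v\le d\lambda_v$ and $\lambda_v\le(\ell_v+\lambda_v)/2$. Thus
$$\ell_v/d\le\lambda_v\le\ell_v.\tag{4.2}$$

Choose an $r$-periodic sequence $s_i\in\Omega$ with $|s_i|=\rho_i$. In the coordinates $y_i=x_i/s_i$, equation (4.1) becomes
$$b_iy_{i+1}=q_i(y_i)-a_iy_{i-1},\tag{4.3}$$
where
$$b_i=s_{i+1}s_i^{-d_i},\qquad a_i=\delta_is_{i-1}s_i^{-d_i},\qquad q_i(y)=s_i^{-d_i}p_i(s_iy).$$
By construction,
$$\max\bigl(|a_i|,\ |b_i|,\ \|q_i-y^{d_i}\|\bigr)=1\quad\text{for every }i,\tag{4.4}$$
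$$\sum_{i=1}^r\log|b_i|^{-1}=\sum_{i=1}^r(d_i-1)\log\rho_i\ \ge\ \lambda_v.\tag{4.5}$$

**Lemma 4.1.** *For all $P\in\mathbb A^2(\bar K)$, we have $h(P)\le\hat h_f(P)+h(f)$.*

*Proof.* Enlarge $L$ so that $P$ is $L$-rational. At a place $v$, evaluate the $y_i$ at $P$ and let $T=\max(|y_0|,|y_1|)$. If $T=|y_1|>1$, then (4.3) and (4.4) give $|y_{i+1}|\ge|y_i|^{d_i}$ for all $i\ge1$, by induction. So $|y_{Nr+1}|\ge T^{d^N}$. Symmetrically, if $T=|y_0|>1$, then $|y_{-Nr}|\ge T^{d^N}$. In all cases,
$$\log^+\|P\|_v\le\lambda_v+d^{-N}\bigl(\log^+\|f^NP\|_v+\log^+\|f^{-N}P\|_v\bigr).$$
Sum over $v$, use (4.2), and let $N\to\infty$. ∎

The next estimate replaces the critical height. It is a non-archimedean relative of the estimates for Lyapunov exponents in terms of critical points in [BS2, CD].

**Proposition 4.2.** *Let $N\ge1$ and $n=(N+2)r+1$. There is $\alpha\in\Omega$ with $\log^+|\alpha|\le\lambda_v$ such that*
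$$\sum_{c}\log^+|x_n(\alpha,c)|\ \ge\ N d^{-2}\,m_n\,\lambda_v,$$
*where $c$ runs over the critical points in $\Omega$ of the polynomial $x_n(\alpha,\cdot)$.*

*Proof.* We may assume $\lambda_v>0$. Let $k_0$ be the subfield of the residue field generated by the $\bar a_i$, the $\bar b_i$ and the coefficients of the $\bar q_i$. Choose a unit $Y_0\in\Omega$ whose reduction is transcendental over $k_0$, and set $\alpha=s_0Y_0$.

For $l\ge1$, put $Y_l(\zeta)=x_l(\alpha,s_1\zeta)/s_l$. These polynomials satisfy (4.3), and $\deg Y_l=m_l$. Let $\nu_l(T)$ be the number of critical points $c$ of $Y_l$ with $|Y_l(c)|>T$. Put
$$S_l=\sum_{Y_l'(c)=0}\log^+|Y_l(c)|=\int_1^\infty\nu_l(T)\,\frac{dT}T.$$
Since $|s_n|\ge1$, it suffices to prove that $S_n\ge Nd^{-2}m_n\lambda_v$.

*Step 1: a recursion.* At every $\zeta\in\Omega$, and for every $l\ge1$,
$$|Y_{l-1}|\le\max(1,|Y_l|),\qquad \max(1,|b_lY_{l+1}|)=\max(1,|Y_l|)^{d_l}.\tag{4.6}$$
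Indeed, the first statement holds for $l=1$. It implies the second by (4.3) and (4.4). The second implies the first for $l+1$.

The set $\{|Y_l|\le T\}$ is a finite disjoint union of closed discs. Since the residue characteristic is zero, such a disc containing $\mu$ zeros of $Y_l$ contains exactly $\mu-1$ critical points. So the number of discs is $\nu_l(T)+1$.

For $T\ge1$, (4.6) shows that this set equals $\{|Y_{l+1}|\le T^{d_l}/|b_l|\}$. Therefore
$$\nu_{l+1}(T^{d_l}/|b_l|)=\nu_l(T)\qquad(T\ge1).$$
In particular $\nu_{l+1}(1)\ge\nu_l(1)$. Splitting the integral for $S_{l+1}$ at $1/|b_l|$ gives
$$S_{l+1}\ \ge\ d_lS_l+\nu_l(1)\log|b_l|^{-1}.\tag{4.7}$$
It remains to show that $\nu_l(1)$ is a definite proportion of $m_l$.

*Step 2: reduction on a disc.* By (4.5), some $\bar b_l$ vanishes. Choose indices $1\le i<j\le i+r$ such that $\bar b_i=\bar b_j=0$ and $\bar b_l\ne0$ for $i<l<j$, according to the following rule.

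- **Case I.** If not all the $\bar b_l$ vanish, choose them with $j\ge i+2$.
- **Case II.** If all the $\bar b_l$ vanish, then $j=i+1$. Choose $j$ with $\bar a_j=0$ if there is such an index.

We shall prove that
$$\nu_{j+1}(1)\ge m_{i+1}.\tag{4.8}$$

Let $D$ be one of the discs of $\{|Y_j|\le1\}$. Identify it with the closed unit disc by an affine coordinate $\tau$. By (4.6), the polynomials $Y_0,\dots,Y_j$ and $b_jY_{j+1}$ have integral coefficients in $\tau$, so we may reduce (4.3). The degree of $\bar Y_j$ is the number of zeros of $Y_j$ in $D$, and is positive.

The reductions $\bar Y_0,\dots,\bar Y_i$ are constant. Otherwise, take $1\le l\le i$ with $\deg\bar Y_l$ maximal. Then $\bar q_l(\bar Y_l)$ has larger degree than $\bar a_l\bar Y_{l-1}+\bar b_l\bar Y_{l+1}$, where for $l=i$ we use $\bar b_i=0$. This contradicts (4.3).

Put $\eta=\bar Y_i$ and $W=\bar Y_{i+1}$. Define polynomials in a new variable $\sigma$ by $Z_i=\eta$, $Z_{i+1}=\sigma$, and
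$$\bar b_lZ_{l+1}=\bar q_l(Z_l)-\bar a_lZ_{l-1}\quad(i<l<j),\qquad E=\bar q_j(Z_j)-\bar a_jZ_{j-1}.$$
Then $\bar Y_j=Z_j\circ W$, and the reduction of $b_jY_{j+1}$ is $E\circ W$. Since $\deg Z_j=m_j/m_{i+1}$, summing over all the discs gives
$$\sum_D\deg W=m_{i+1}.\tag{4.9}$$

*Step 3: $E$ has at least two distinct roots.* Since $\bar b_j=0$, condition (4.4) says that
$$\bar a_j\neq0\quad\text{or}\quad\bar q_j\ne y^{d_j}.\tag{4.10}$$

In Case I, let $\mu=\deg Z_j$, so that $0<\deg Z_{j-1}<\mu$. If $E$ has only one root, then $E=U^{d_j}$ for a polynomial $U$ of degree $\mu$. Hence
$$\prod_{\omega^{d_j}=1}(Z_j-\omega U)=\bar a_jZ_{j-1}-\bigl(\bar q_j(Z_j)-Z_j^{d_j}\bigr).$$
The right side has degree less than $(d_j-1)\mu$, because $q_j$ is centered. On the left, all factors but at most one have degree $\mu$. So both sides vanish. Then $\bar a_jZ_{j-1}$ is a polynomial in $Z_j$. Comparing degrees gives $\bar a_j=0$, and then $\bar q_j=y^{d_j}$. This contradicts (4.10).

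In Case II, $E=\bar q_j(\sigma)-\bar a_j\eta$ is monic and centered, so it suffices to show that $E\ne\sigma^{d_j}$. If $\bar a_j=0$, this is (4.10). Otherwise no $\bar a_l$ vanishes. The relations $\bar a_l\bar Y_{l-1}=\bar q_l(\bar Y_l)$ for $1\le l\le i$ then give $\bar Y_0\in k_0[\eta]$. So $\eta$ is transcendental over $k_0$, and $E(0)\ne0$.

*Step 4: conclusion.* By Step 3, $E$ has a critical point $\gamma$ with $E(\gamma)\ne0$. The polynomial $W-\gamma$ divides the nonzero polynomial $(E\circ W)'$. Lifting zeros, we find at least $\deg W$ critical points of $Y_{j+1}$ in $D$ at which $|b_jY_{j+1}|=1$. At these points $|Y_{j+1}|>1$. Together with (4.9), this proves (4.8).

The pair $(i,j)$ can be translated by multiples of $r$, as long as $i\ge1$. Given $l\ge2r+1$, translate it so that $l-r\le j\le l-1$. Then $i\ge l-2r\ge1$, and
$$\nu_l(1)\ge\nu_{j+1}(1)\ge m_{l-2r+1}=d^{-2}m_{l+1}.$$
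Now (4.7) gives
$$\frac{S_{l+1}}{m_{l+1}}\ge \frac{S_l}{m_l}+d^{-2}\log|b_l|^{-1}\qquad(l\ge2r+1).$$
Sum over $2r+1\le l\le(N+2)r$ and apply (4.5). ∎

## 5. Hénon maps are differentially free

In this section $f$ is in normal form and $h(f)>0$. Every positive iterate of $f$ has the same properties.

We use the monomial basis of Bousch [Bo]. A *reduced monomial* is a finite product $\prod_{i\in\mathbb Z}x_i^{e_i}$ with $0\le e_i<d_i$. The reduced monomials span $\bar K[x,y]$, because rewriting $x_i^{d_i}$ by means of (4.1) lowers the number of factors.

We have $\deg x_i=m_i$ for $i\ge1$, and $\deg x_i=1/m_{i+1}$ for $i\le0$. Define
$$\deg^\pm g=\lim_{N\to\infty}d^{-N}\deg(g\circ f^{\pm N}).$$
On a reduced monomial, $\deg^+=\sum e_im_i$ and $\deg^-=\sum e_i/m_{i+1}$. Each of these numbers determines the monomial, by uniqueness of mixed-radix expansions. Hence the limits exist for all $g\neq0$, and $\deg^\pm g$ is the maximum of $\deg^\pm$ over the reduced monomials occurring in $g$. We set $\deg^\pm0=-\infty$.

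In particular, $\deg^+g>0$ for nonconstant $g$. Since $\deg^+(g\circ f)=d\deg^+g$, we obtain:

$(\ast)$ *If $g\circ f=cg+c'$ with $c,c'\in\bar K$, then $g$ is constant.*

This recovers the absence of invariant curves [BS1]. The proof of Proposition 5.2 also recovers the absence of invariant foliations [Br].

**Lemma 5.1.** *Let $\xi$ be a polynomial vector field and let $\kappa\in\{0,1\}$. If $\xi\circ f=Df\cdot\xi+\kappa\dot f$, then $\xi=0$ and $\kappa=0$.*

*Proof.* Let $\xi_0,\xi_1$ be the components of $\xi$. Define $\xi_i$ for all $i\in\mathbb Z$ by
$$\xi_{i+1}+\delta_i\xi_{i-1}=p_i'(x_i)\xi_i+\kappa\bigl(\dot p_i(x_i)-\dot\delta_ix_{i-1}\bigr).\tag{5.1}$$
The hypothesis says that $\xi_{i+r}=\xi_i\circ f$ for $i=0,1$, and hence for all $i$.

The ratios $\deg^+\xi_i/m_i$ are therefore periodic. Suppose that their maximum $\theta$ exceeds $1$, and that it is attained at the index $i+1$. Then (5.1) gives $\theta d_im_i\le(d_i-1+\theta)m_i$, which forces $\theta\le1$. Thus $\deg^+\xi_i\le\deg^+x_i$ for all $i$. Solving (5.1) for $\xi_{i-1}$ instead, the same argument gives $\deg^-\xi_i\le\deg^-x_i$.

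By the first inequality, no reduced monomial of $\xi_i$ involves $x_l$ with $l>i$. By the second, none involves $x_l$ with $l<i$. It follows that $\xi_i=\alpha_ix_i+\beta_i$, with $r$-periodic $\alpha_i,\beta_i\in\bar K$.

Substitute this in (5.1), and regard both sides as polynomials in the independent variables $x_{i-1},x_i$. Note that $\deg\dot p_i\le d_i-2$. The coefficient of $x_i^{d_i}$ gives $\alpha_{i+1}=d_i\alpha_i$, so every $\alpha_i$ vanishes by periodicity. The coefficient of $x_i^{d_i-1}$ then gives $\beta_i=0$. Finally $\kappa\dot p_i=0$ and $\kappa\dot\delta_i=0$ for all $i$. Since $h(f)>0$, we get $\kappa=0$. ∎

**Proposition 5.2.** *The map $f$ is differentially free.*

*Proof.* Here $F$ is an automorphism of $\mathbb A^4$. So $F(Z)\subset Z$ implies $F(Z)=Z$, by Noetherianity. After passing to an iterate, we may assume that $Z$ is irreducible.

Suppose that $Z$ does not dominate $\mathbb A^2$. The closure of its image is irreducible and invariant. It is not a curve, by $(\ast)$, so it is a point. It remains to exclude dominant $Z$ of dimension $2$ or $3$.

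*Dimension 2.* As in Lemma 3.2, the barycentres of the general fibres define a rational vector field $\xi$ with $\xi\circ f=Df\cdot\xi+\dot f$. Since $Df$ is everywhere invertible, the polar curve of $\xi$ is invariant. It is empty by $(\ast)$. So $\xi$ is polynomial, contradicting Lemma 5.1.

*Dimension 3.* Now $Z=\{\Phi=0\}$, where $\Phi\circ F=c\Phi$ and $\Phi$ has positive degree in the fibre variables $u$. The part of $\Phi$ of top degree in $u$ is preserved up to a scalar by $(P,u)\mapsto(fP,Df(P)u)$. After passing to an iterate, so is each of its irreducible factors. Choose a factor $\omega$ of positive degree $q$ in $u$. It is homogeneous in $u$.

Suppose $q\ge2$. The discriminant of the binary form $\omega$ is a nonzero polynomial on $\mathbb A^2$. It is preserved by $f$ up to a scalar, because $J=\det Df$ is constant. By $(\ast)$ it is a nonzero constant. Then $\{\omega=0\}\subset\mathbb A^2\times\mathbb P^1$ is an irreducible finite étale cover of $\mathbb A^2$ of degree $q$. This is impossible, since $\mathbb A^2_{\bar K}$ is simply connected in characteristic zero.

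Suppose $q=1$. Then $\omega$ is a nonzero polynomial $1$-form with $f^*\omega=c_1\omega$. Write $\mathrm d\omega=g\,\mathrm dx\wedge\mathrm dy$. Then $J\cdot(g\circ f)=c_1g$, so $g$ is constant.

If $g=0$, then $\omega=\mathrm dH$ for a nonconstant polynomial $H$, and $H\circ f=c_1H+c'$. This contradicts $(\ast)$. If $g\ne0$, then $c_1=J$. The nonzero polynomial vector field $\xi$ defined by $\iota_\xi(\mathrm dx\wedge\mathrm dy)=\omega$ is then invariant under $f$. This contradicts Lemma 5.1 with $\kappa=0$. ∎

## 6. Proof of Theorem A

Put $N=2^{12}e\,d^4$, $n=(N+2)r+1$ and $m=m_n$. Let $u_0,u_1$ be the fibre coordinates on $T\mathbb A^2$, and define
$$u_{i+1}=p_i'(x_i)u_i-\delta_iu_{i-1}+\dot p_i(x_i)-\dot\delta_ix_{i-1}\qquad(i\ge1).\tag{6.1}$$
Then $u_i(jP)=\frac d{dt}\,x_i(P)$. The polynomial $u_n$ is affine in $(u_0,u_1)$, and its coefficient of $u_1$ is $\partial x_n/\partial x_1$.

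Since $x_n$ is monic in $x_1$, the ring $\bar K[x_0,x_1,u_0,u_1]$ is free of rank $m$ over the polynomial ring $\bar K[x_0,z,u_0,u_1]$, where $z=x_n$. The characteristic polynomial of $u_n$ is
$$R(x_0,z,u_0,u_1,w)=\prod_{\zeta:\ x_n(x_0,\zeta)=z}\bigl(w-u_n(x_0,\zeta,u_0,u_1)\bigr).$$
It is a power of an irreducible polynomial $R_0$, which generates the ideal of relations among $x_0,x_n,u_0,u_1,u_n$.

**The degree of $R$.** The total degree on $\bar K(x_0,z,u_0,u_1,w)$ is the negative of a valuation. Extend it to an algebraic closure. Fix a root $\zeta$, evaluate all $x_i$ and $u_i$ at $x_1=\zeta$, and put $\gamma_i=\max(0,\deg x_i)$. Then $\gamma_0=\gamma_n=1$, and (4.1) gives
$$d_i\gamma_i\le\max(\gamma_{i-1},\gamma_{i+1})\qquad(0<i<n).$$
If $\gamma_i>0$, one of its neighbours is at least $2\gamma_i$. The doubling then continues in the same direction until it reaches an endpoint. Hence $\gamma_i\le\max(2^{-i},2^{i-n})$.

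It follows that $\sum_{0<i<n}\gamma_i\le2$, and that the last two terms of (6.1) have degree at most $1$ for $0<i<n$. By induction using (6.1),
$$\deg u_n\le1+\sum_{0<i<n}(d_i-1)\gamma_i\le 2d.$$
Therefore $\deg R\le2dm$.

**The height of $R$.** The coefficient of $u_1^m$ in $R$ is
$$\mathcal D(x_0,z)=\pm\operatorname{Res}_{x_1}\bigl(x_n-z,\ \partial x_n/\partial x_1\bigr).$$
At a place $v$ of $K(f)$, take $\alpha$ from Proposition 4.2. Then $\mathcal D(\alpha,z)=\pm m^m\prod_c(z-x_n(\alpha,c))$, where $c$ runs over the critical points of $x_n(\alpha,\cdot)$. By Proposition 4.2 and Gauss's lemma,
$$Nd^{-2}m\lambda_v\ \le\ \log\|\mathcal D(\alpha,\cdot)\|_v\ \le\ \log\|R\|_v+2dm\,\lambda_v .$$
Summing over $v$ and using (4.2), we obtain
$$\frac{h[R]}{\deg R}\ \ge\ \frac{N-2d^3}{2d^4}\,h(f)\ >\ 2^{10}e\,h(f).\tag{6.2}$$

**Counting small points.** Call $P$ *small* if $[K(f,P):K]\le e$ and $\hat h_f(P)\le d^{-N-2}h(f)$. We have $\hat h_f(f^iP)\le d^i\hat h_f(P)$ for $i\ge0$. So for small $P$, Lemma 4.1 shows that $P$ and $f^{N+2}P$ have height at most $2h(f)$. Note that $x_n(P)$ is the second coordinate of $f^{N+2}P$.

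The point $(x_0,x_n,u_0,u_1,u_n)(jP)$ is a zero of $R$. By Lemma 2.1 its height is at most $(4+12e)h(f)\le16e\,h(f)$. By (6.2), Lemma 2.2 applies with $s=5$ and $H=16e\,h(f)$. It yields a nonzero polynomial
$$\Psi=G(x_0,x_n,u_0,u_1,u_n)\in\bar K[x_0,x_1,u_0,u_1]$$
that vanishes at $jP$ for every small $P$. Its degree is bounded in terms of $d$ and $e$.

Take $M$ and $B$ from Lemma 2.3, which applies by Proposition 5.2, and put $\varepsilon=d^{-N-2-M}$. If $P$ is counted in Theorem A, then $P,fP,\dots,f^MP$ are all small. So there are at most $B$ such points. ∎

## 7. Proofs of the corollaries

We first recall the structure of a non-isotrivial Lattès map $f$ over $L$; see [Mi]. Its postcritical set consists of four points and is defined over $L$. The double cover $\pi:\mathcal E\to\mathbb P^1$ branched there is, over $\bar K$, an elliptic curve with nonconstant $j$-invariant. The map $f$ is induced by a map $Q\mapsto aQ+b$, with $a\in\mathbb Z$ and $2b=0$. The preperiodic points of $f$ are the images of the torsion points.

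**Corollary C.** Choose $t\in L$ with $[L:k(t)]\le e$. Preperiodic points have canonical height zero, so Theorem B proves (1) for non-Lattès maps.

In the Lattès case, $\mathcal E$ and $\pi$ are defined over an extension of $L$ of degree at most $4$. A preperiodic point in $\mathbb P^1(L)$ lifts to a torsion point, of some order $n$, over a further extension of degree at most $2$. Hence $X_1(n)$ is dominated by a curve of gonality at most $8e$, and so has gonality at most $8e$. The gonality of $X_1(n)$ tends to infinity with $n$ [Ab]. This bounds $n$, and proves (1).

For (2), use the Jung–van der Kulk theorem over $L$, as in [FM, §2]. It conjugates the automorphism over $L$ to a composition of maps $(y,p_i(y)-\delta_ix)$ with $\prod d_i=d$. Translations of the $x_i$ over $L$ center the $p_i$. Rescalings $x_i=s_iy_i$ with $s_{i+1}=\operatorname{lead}(p_i)\,s_i^{d_i}$ make them monic. The condition $s_{r+1}=s_1$ requires only one $(d-1)$-th root. So there is a normal form over an extension of degree at most $d-1$. It has positive height, by non-isotriviality, and Theorem A applies. ∎

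The formulation in [JX] counts all preperiodic $x\in\mathbb P^1(\bar L)$ such that $L(x)$ has gonality at most $e$. It follows from (1): each such $x$ has an orbit of bounded size, and a map of degree $d$ has boundedly many points with orbits of bounded size.

**Corollary D.** The inequalities are trivial when their right sides vanish. Otherwise, in (1), the points $P,fP,\dots,f^BP$ are distinct. By Theorem A, one of them has canonical height greater than $\varepsilon h(f)$. Thus $\hat h_f(P)>\varepsilon d^{-B}h(f)$. Theorem B gives (2) for non-Lattès maps in the same way.

In the Lattès case, choose the twist over $L$ of the double cover on which $x$ lifts to two rational points $Q,Q'$. Then $Q-Q'$ is a non-torsion $L$-point of its Jacobian, with Néron–Tate height a fixed multiple of $\hat h_f(x)$. By Lang's conjecture for elliptic curves over function fields, proved in [HS], this height is at least $c(L)\,h(j(\mathcal E))$. Finally $h_M(f)\le C(d)\,h(j(\mathcal E))$, because the flexible Lattès maps of degree $d$ form, up to conjugacy, finitely many algebraic families over the Legendre line. ∎

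*Remark.* Silverman's conjecture also asks for a lower bound in terms of the minimal resultant. For non-isotrivial $f$, this follows from Corollary D. Conjugate $f$ over $L$ so that $x,fx,f^2x$ become $0,1,\infty$. By Lemma 3.1(1) and (3.1), the resulting map has height $O(\hat h_f(x)+h_M(f))$, which is $O(\hat h_f(x))$. The degree of its resultant divisor is $2d[L:K]$ times its height.

**Corollary E.** The pairs $(b,P)$ with $P$ of exact period $N$ form a variety that is quasi-finite over the parameter curve. Suppose that it has infinitely many points of degree at most $e$ over $E$. By Frey's theorem [Fr], one of its geometric components is then a curve of gonality at most $2e$. Over the function field of this curve, the family has a rational cycle of length $N$. Corollary C gives $N\le B(d,2e)$. ∎
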